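# Universality of the Spin Quantum Hall Transition in Class C Network Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** The critical behaviour of the spin quantum Hall transition is known from special class C networks whose averages are those of classical percolation. A general node leads instead to paths which cross one another and carry weights of both signs. We prove that the percolation behaviour survives. We consider networks on the triangular lattice with any fixed number of channels, whose random $S$-matrices have a threefold symmetric law and are close in mean to the percolation nodes, but are otherwise arbitrary. Each such family has exactly one critical point. The localisation length diverges there with exponent $4/3$, the density of states vanishes with exponent $1/7$, and the mean conductance has the conformally invariant limit predicted by Cardy. More precisely, the mean conductance agrees with that of near-critical percolation, up to a power of the sample size, uniformly across the transition. The proof is a renormalisation group for signed measures on permutations.

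## I. Introduction

In a network model of localisation [1], a particle moves along the directed edges of a graph and is scattered unitarily at the nodes. In symmetry class C [2] it carries a two-component spinor, which undergoes a random SU(2) rotation on every edge. Planar networks of this kind describe the spin quantum Hall transition in disordered superconductors [3].

Gruzberg, Ludwig and Read [4] found that on the L-lattice the mean conductance and density of states are averages over percolation hulls. This gave the exponent $4/3$ for the localisation length and $1/7$ for the density of states. Cardy [5] then computed the critical conductance. Beamond, Cardy and Chalker [6] extended the classical description to all graphs whose nodes have two incoming edges.

These values are of physical interest because they are believed to describe a whole universality class, and the transition has been studied numerically in this light [8]. The mapping itself does not establish universality. Cardy [7] showed that with three incoming edges the classical weights are already, in general, of both signs. The paths also cross. Planarity, monotonicity, duality and the probabilistic interpretation are therefore all lost. To our knowledge, not even the uniqueness of the critical point has been proved for such a network.

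In this paper we prove all three predictions for every threefold symmetric network near a percolation network. The main step is to show that a symmetric local perturbation of percolation, however non-planar and whatever its signs, acts at large distances like a change of density. The remainder has scaling dimension greater than two. We obtain this from the relation between radial SLE and Dyson's Brownian motion, introduced by Cardy [17], and from explorations of the kind used by Garban, Pete and Schramm [13]. The perturbation is then summed to all orders by a polymer renormalisation group in the style of Brydges and Yau [18]. An analogous universality theorem for the Ising model, proved by different methods, is in [22].

The result is perturbative, uses the threefold symmetry, and concerns disorder averages. We work on the triangular lattice, where the percolation theory we need is classical. Conformal invariance on the square lattice has recently been announced [23], but we do not treat the L-lattice here.

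Section II defines the model and states Theorems 1–3. Section III performs the quenched average. Section IV studies a single local perturbation, and Sec. V constructs the renormalisation group. The theorems are proved in Secs. VI and VII. An estimate for annuli is left to the Appendix.

## II. The model and the main theorems

Let $\Lambda=\mathbb Z+\mathbb Z\omega$, with $\omega=e^{2\pi i/3}$. The *principal* edges run from $x$ to $x+\omega^a$, $a=0,1,2$. We add to every bond a fixed number $n\ge0$ of pairs of oppositely directed edges. Each node then has $N=3+6n$ incoming and $N$ outgoing edges.

Each edge carries an independent Haar-distributed $u_e\in SU(2)$. Each node carries a matrix $S_x\in Sp(N)$, that is, a $2N\times2N$ unitary matrix with $\sigma_yS\sigma_y=\bar S$. The evolution operator $\mathcal U$ applies the $S_x$ and then the $u_e$.

Let $R_+$ be the permutation which turns each principal edge left through $120^\circ$ and reflects each extra edge into its partner. Let $R_-$ turn right instead. Call $R_+$ black and $R_-$ white. When every node is a permutation, the edges decompose into paths, which we call *strands*. When every node is $R_\pm$, the strands are the interfaces of site percolation, together with trivial cycles of length two or three.

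Let $\lambda_\pm$ be probability measures on $Sp(N)$, invariant under the relabelling of edges by a $120^\circ$ rotation, with
$$\int\|S-R_\pm\|\,d\lambda_\pm(S)\le\varepsilon. \tag{2.1}$$
We take the $S_x$ independent with law $p\lambda_++(1-p)\lambda_-$, and write $\mathbb E_p$ for the average over all disorder.

Condition (2.1) allows weak tunnelling at every node, and also rare scatterers of arbitrary strength. For example, take $n=0$ and let $S$ be the real rotation about $(1,1,1)$ through $\pm\alpha$, with $\alpha$ slightly above $2\pi/3$. The weight given in [7] to three straight passages through the node is $((1+2\cos\alpha)/3)^3$, which is negative.

A *sample* is a bounded domain $D$, whose boundary consists of disjoint simple polygons made of lattice bonds, with two disjoint closed boundary arcs or components marked. For an integer $R$, put random nodes inside $RD$, delete the sites on the two dilated arcs, and put $R_-$ everywhere else. The edges at the deleted sites form two *leads*. The rest of the boundary is a reflecting *wall*.

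Let $t$ be the transmission matrix from the first lead to the second at zero quasi-energy. The eigenvalues of $t^\dagger t$ occur in equal pairs $T_i,T_i$. The conductance and its generating function are
$$g_R=2\sum_iT_i,\qquad Z_R(x)=\prod_i(1-T_i+xT_i).$$
For permutation nodes, let $\mathcal N_R$ be the number of strands from the first lead to the second. Write $\mathbf E_q$ for expectation in site percolation with black density $q$.

In the following theorems $\varepsilon\le\varepsilon_0$, where $\varepsilon_0>0$ depends only on $n$.

**Theorem 1.** *There are $p_c\in(0,1)$, $c>0$ and a function $q:[0,1]\to[0,1]$ with*
$$q(p_c)=\tfrac12,\qquad \tfrac14\le\frac{q(p)-\frac12}{p-p_c}\le4\quad(p\ne p_c), \tag{2.2}$$
*such that for every sample $D$, all $R$, all $p$ and all $|x|\le1$,*
$$\big|\mathbb E_pZ_R(x)-\mathbf E_{q(p)}x^{\mathcal N_R}\big|+\big|\mathbb E_pg_R-2\,\mathbf E_{q(p)}\mathcal N_R\big|\le C_DR^{-c}. \tag{2.3}$$

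Suppose $D$ is simply connected. In percolation $\mathcal N_R$ is then the number of black clusters joining the leads. Hence $\mathbb E_pg_R$ tends to $0$ for $p<p_c$ and to $2$ for $p>p_c$. At $p_c$ it tends to twice the explicit conformal invariant predicted in [5] and established for percolation in [16]. Also $1-\mathbb E_{p_c}Z_R(0)$ tends to Cardy's crossing formula [9]. Since (2.3) is uniform in $p$, the whole crossover between the plateaux is that of percolation.

To define the localisation length, let $D$ be the region between concentric lattice hexagons of radii 1 and 2, with its two boundary components as leads. Put
$$\xi(p)=\inf\{\xi\ge1:\ \mathbb E_pg_R\le e^{-R/\xi}\text{ for all }R\ge\xi\}.$$

**Theorem 2.** *$\xi(p)$ is finite for every $p\neq p_c$, and $\xi(p)=|p-p_c|^{-4/3+o(1)}$ as $p\to p_c$.*

The density of states $\varrho$ on the infinite lattice is the mean spectral measure of $\mathcal U$ in the variable $e^{iE}$, averaged over the $2N$ basis states leaving a node.

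**Theorem 3.** *At $p=p_c$,*
$$\frac{\varrho([-E,E])}{2E}=E^{1/7+o(1)}\qquad(E\downarrow0).$$

## III. The quenched average

We need classical weights for arbitrary nodes in $Sp(N)$, but only their existence and continuity. The argument uses the supersymmetry found in [4] and employed in [7]. Let $\delta_\pm$ be the unit masses at $R_\pm$.

**Lemma 1.** *There are rotation-invariant signed measures $w_\pm$ on permutations, of total mass one and within $C\varepsilon$ of $\delta_\pm$, with the following property. Let $\langle\cdot\rangle$ denote summation against the product over the random nodes of $w_p=pw_++(1-p)w_-$. Then*
$$\mathbb E_pZ_R(x)=\langle x^{\mathcal N_R}\rangle,\qquad \mathbb E_pg_R=2\langle\mathcal N_R\rangle.$$
*If each internal edge of a finite network is multiplied by $z\in(0,1)$, the mean determinant of a $2\times2$ block of its scattering matrix is the weight of the corresponding strand, with a factor $z^2$ for each internal edge on it.*

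*Proof:* Attach to each edge the Fock space $\mathrm{Sym}(\mathbb C^2)\otimes\bigwedge(\mathbb C^2)$, with generators $b_1,b_2,f_1,f_2$, and let $\Gamma$ denote second quantisation. The Haar average of $\Gamma(u)$ is the projection $\Pi$ on the singlets
$$1,\qquad f_1f_2,\qquad b_1f_2-b_2f_1,$$
which span $\mathbb C^{2|1}$.

For $z<1$, the supertrace over the internal edges of the product of the $\Gamma(S_x)$ and $\Gamma(zu_e)$ is $\Gamma(\mathcal S)$, where $\mathcal S$ is the scattering matrix of the network. This is the usual Gaussian formula, in which the bosonic and fermionic determinants cancel. Thus the edge average of $\Pi\Gamma(\mathcal S)\Pi$ is multilinear in the operators $\mathcal V(S_x)=\Pi\Gamma(S_x)\Pi$.

Multiplication by the two non-trivial singlets, together with the adjoint operators, generates $sl(2|1)$ on $\mathbb C^{2|1}$. The sums of these singlets over the $N$ edges of a node are $Sp(N)$-invariant. Hence $\mathcal V(S)$ commutes with the diagonal action of $gl(2|1)$. By super Schur–Weyl duality [19], this commutant is spanned by the graded permutations, which are the $\mathcal V(\pi)$ for permutation matrices $\pi$. All these operators are real, since $\bar S$ differs from $S$ by SU(2) matrices on the edges.

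Apply a fixed linear right inverse of $w\mapsto\sum_\pi w(\pi)\mathcal V(\pi)$ to $\int\mathcal V\,d\lambda_\pm-\mathcal V(R_\pm)$, add $\delta_\pm$, and average over rotations. This defines $w_\pm$. The bound $C\varepsilon$ holds because $\mathcal V$ is a polynomial. The vacuum matrix element shows that the mass is one.

We may therefore replace every node by a permutation with weight $w_p$. Bounded convergence extends this to $z=1$. The matrix elements of $\Gamma(\mathcal S)$ between states with $f_1f_2$ on sets $I,J$ of lead edges are the minors $\det t_{IJ}$. Their sum over $|I|=|J|=k$ is invariant under symplectic rotations of the leads, so it is the $k$-th elementary symmetric function of the $T_i$. For permutation nodes it equals $\binom{\mathcal N_R}{k}$. ∎

## IV. Local perturbations of percolation

### Facts about percolation

Write $\mu_q=q\delta_++(1-q)\delta_-$, and let $B_r$ be the disc of radius $r$ about the origin. We use the following results.

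**(F1)** Let $\pi_k(a,b)$ be the critical probability of $k$ alternating arms across an annulus of radii $a<b$, and put $\pi_k(b)=\pi_k(1,b)$. These probabilities are quasi-multiplicative, with exponents $1/4$, $5/4$, $35/12$ for $k=2,4,6$. In a half-plane, two and three alternating arms have probability at most $Ca/b$ and $C(a/b)^2$. Up to constants, all these upper bounds hold for every $q$ [10, 11].

**(F2)** Put $s(r)=r^2\pi_4(r)$. The correlation length $\ell(q)$ satisfies $|q-\frac12|\,s(\ell(q))\asymp1$, so $\ell(q)=|q-\frac12|^{-4/3+o(1)}$. Below this scale, arm probabilities are comparable to the critical ones, the Russo–Seymour–Welsh (RSW) bounds hold, and the crossing probability of a rhombus of side $R$ has derivative $\asymp s(R)$ in $q$. The probability that an interface crosses an annulus of radii $r,2r$ tends to zero as $r/\ell(q)\to\infty$ [11]. By RSW, a quadrilateral of large extremal length is unlikely to be crossed, however rough its boundary [15].

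**(F3)** Let $r\to\infty$ with $|q-\frac12|s(r)\to0$, and measure lengths in units of $r$. In a smooth simply or doubly connected domain, the macroscopic interfaces have the conformally invariant critical limit. In a simply connected domain the exploration path converges to SLE$_6$ [9, 12, 13, 21]. The doubly connected case, which includes flat cylinders, follows by gluing simply connected pieces [14].

### Routings

Permutations at the sites of a finite set $W$ determine a bijection from the edges entering $W$ to those leaving it. We call this the *routing* of $W$. Let $K$ be a signed measure on routings, with total variation $|K|$. Its *extension* to $W'\supset W$ is obtained by filling $W'\setminus W$ with independent percolation $\mu_q$.

Extension does not increase $|K|$. If $K$ has mass zero, extension multiplies $|K|$ by at most the probability that four strands join $W$ to the outside of $W'$. Indeed, with at most one strand in and one out, the routing of $W'$ does not depend on that of $W$.

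A *quad* $Q$ is a simply connected lattice domain whose boundary is coloured in four alternating arcs. The four interfaces at the marked points $x_1,\dots,x_4$ are alternately incoming and outgoing. They can therefore be paired in only two ways, even by a non-planar routing. For $K$ on routings of $B_r\subset Q$, let $K(Q)$ be the weight of the event that $x_1$ is joined to $x_2$, with $\mu_q$ in $Q\setminus B_r$. Let $Q_0$ be the disc $B_{Lr}$ with equally spaced marked points.

**Proposition 1.** *There is an absolute constant $C$ such that, for every large $L$, there are $r_0$ and $\eta>0$ with the following property. Let $r\ge r_0$ and $|q-\frac12|s(Lr)\le\eta$. Let $K$ be a measure of mass zero on routings of $B_r$, invariant under $120^\circ$ rotation, with $K(Q_0)=0$. Then its extension to $B_{Lr/3}$ has total variation at most $CL^{-2.15}|K|$.*

*Proof:* Take any sequence of invariant measures $K_i$ of mass zero with $|K_i|\le1$, $r_i\to\infty$ and $|q_i-\frac12|s(r_i)\to0$. Measure lengths in units of $r_i$. A continuum quad is a pair $(f,\theta)$, where $f$ is a bounded univalent map of the unit disc with $f(0)=0$ and $f'(0)=e^T\ge80$, and $\theta$ lists the four marked angles. Let $\gamma(\theta)$ be their smallest cyclic gap. Convergence of quads means locally uniform, bounded convergence of $f$, and convergence of $\theta$.

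*Step 1: a limit function and its regularity.* Explore the interfaces from $\partial B_1$ outwards, until they return or reach the lattice hexagon of radius 3. Let $\mathcal H$ be the filled explored set. Its boundary colour changes exactly at the $m$ tips on the hexagon. Given $\mathcal H$, the pairing of the $x_k$ is determined by the inner routing and by the pairing of the $m+4$ marked points of the annulus $Q\setminus\mathcal H$.

The number $m$ has exponential tails. By the half-plane three-arm bound, two tips are within distance $d$ with probability at most $Cd$. Two adjacent tips at distance $d$ bound an arc of $\partial\mathcal H$ of harmonic measure at least $cd$, because a Brownian path started between them passes around one of them with probability bounded below. Thus the smallest gap $\gamma'$ between tips, in conformal coordinates, satisfies $\mathbf E[m\,\gamma'^{-0.9}]\le C$.

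By Lemma 3(a) of the Appendix, the law of the pairing in $Q\setminus\mathcal H$ is asymptotically a function of the conformal parameters of this marked annulus. By compactness this holds uniformly over hulls with $m$ and $1/\gamma'$ bounded. So $K_i(Q_i)-K_i(Q_i')\to0$ whenever $Q_i$ and $Q_i'$ have the same limit. A diagonal argument gives a subsequence and a continuous function $k$, with $|k|\le1$, such that $K_i(Q_i)\to k(Q)$ whenever $Q_i\to Q$.

Now let $Q$ have $e^T=100$. Let $\phi$ be bounded and univalent on $Q$, with $\phi(0)=0$, $\phi'(0)=1$ and $|\phi(z)-z|\le\delta$ on $B_{20}$. We claim that
$$|k(Q)-k(\phi Q)|\le C\delta^{0.9}\gamma(\theta)^{-0.9}. \tag{4.1}$$
We may assume $\delta$ small. Interpolating between the identity on $B_5$ and $\phi$ outside $B_{10}$ gives a $(1+C\delta)$-quasiconformal map from $Q\setminus\mathcal H$ to $\phi Q\setminus\mathcal H$ which respects the marked points. The moduli of these annuli lie in a fixed compact interval. In cylinder coordinates the map extends by reflection to the plane, and so is within $C\delta$ of a translation. The conformal parameters therefore differ by at most $C\delta$. Lemma 3(b), averaged over $\mathcal H$, gives (4.1).

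*Step 2: a martingale.* The quantity $K_i(Q)$ is a martingale when an interface is explored from a marked point. By (F3) and locality, $k$ is a martingale under radial SLE$_6$ from any marked point, as long as the gaps stay positive and $e^T\ge100$. This follows first for smooth $Q$, and then for all $Q$ by continuity.

Grow the four curves in turn, by equal small increments of capacity, and stop if a gap falls to $\gamma_0$. As the increment tends to zero we obtain the Loewner chain driven, each at rate $1/4$, by
$$d\theta_a=\sqrt{3/2}\,dB_a+\tfrac14c_a\,dt,\qquad c_a=\sum_{b\ne a}\cot\frac{\theta_a-\theta_b}2 .$$
Under this chain $T$ decreases at unit rate. On the stopping event $k$ tends to zero with $\gamma_0$, by (F2), since all four interfaces must reach $B_1$ for $K$ to have any effect. Hence, with $\zeta$ the first collision time and $T_0=\log100$,
$$k(Q)=\mathbf E[k(Q_t);\,t<\zeta]\qquad(t\le T-T_0). \tag{4.2}$$

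*Step 3: the spectrum.* Let $P_t$ be the semigroup of $\theta$ killed at $\zeta$, and put
$$\psi=\prod_{a<b}\Big|\sin\frac{\theta_a-\theta_b}2\Big|^{1/3},\qquad \Sigma=\sum_{a\ne b}\csc^2\frac{\theta_a-\theta_b}2 .$$
We have $\partial_a\log\psi=c_a/6$ and $\sum_ac_a^2=\Sigma-20$. The generator applied to $\psi$ therefore gives $\frac1{16}(\sum_ac_a^2-\Sigma)\psi=-\frac54\psi$. Thus
$$P_tF=e^{-5t/4}\psi\,\tilde P_t(F/\psi),$$
where $\tilde P_t$ is the non-colliding Dyson process with drift $c_a/2$. Its invariant law $\varpi$ is proportional to $\psi^4$.

Under $\tilde P_t$ the mean angle is a Brownian motion of variance $3t/8$, independent of the gaps. Its $j$-th Fourier mode decays at rate $3j^2/16$. The modes $j=\pm2$ would give total dimension $\frac54+\frac34=2$, and this is where the symmetry is used. For threefold symmetric functions $j$ is a multiple of 3, so the non-zero rates are at least $27/16$.

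For the gaps, drive two copies with the same noise and the same mean angle. Since $(\cot\frac x2)'\le-\frac12$, their difference $v$ obeys
$$\frac{d}{dt}|v|^2\le-\frac12\sum_{a<b}(v_a-v_b)^2=-2|v|^2.$$
This contraction implies a spectral gap of at least one, and Wang's Harnack inequality [20]. The simplex of gaps is bounded, so the latter makes $\tilde P_t$ bounded from $L^2$ to $L^\infty$, and by symmetry from $L^1$ to $L^\infty$. For threefold symmetric $F$ and $t\ge1$ we obtain
$$\big|P_tF-e^{-5t/4}\psi\,\varpi(F/\psi)\big|\le Ce^{-9t/4}\,\varpi(|F|/\psi). \tag{4.3}$$
In particular $P_t(\gamma^{-0.9})\le Ce^{-5t/4}$.

Let $F_T(\theta)$ be the value of $k$ on the round disc of radius $e^T$. Any quad with parameters $(T,\theta)$ is the image of this disc under a map $\phi$ which, by Koebe's theorem, is within $Ce^{-T}$ of the identity on $B_{20}$. Apply (4.2) to both quads with the same driving process, up to time $T-T_0$, and then use (4.1). This gives
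$$|k(Q)-F_T(\theta)|\le Ce^{-0.9T}e^{-5T/4}=Ce^{-2.15T}.$$
By (4.2) again, $F_{T+1}=P_1F_T+O(e^{-2.15T})$, with a threefold symmetric error. Iterating and using (4.3), we find a constant $\alpha$ such that
$$k(Q)=\alpha\,e^{-5T/4}\psi(\theta)+O(e^{-2.15T}). \tag{4.4}$$
This holds first for $T\in T_0+\mathbb N$, and then for all $T\ge T_0$ by (4.2). The implied constant is absolute.

*Step 4: return to the lattice.* If $k(Q_0)=0$, then $|\alpha|\le CL^{-0.9}$. Hence $|k(Q)|\le Ce^{-2.15T}$ for all $Q\subset B_L$. The sequence $K_i$ was arbitrary, so for suitable $r_0$ and $\eta$,
$$|K(Q)|\le C(r/\rho)^{2.15}|K|\qquad\text{whenever }B_\rho\subset Q\subset B_{Lr}. \tag{4.5}$$
Sequences of quads with a vanishing gap cause no difficulty, because $K(Q)\to0$ along them.

Explore all strands from $\partial B_{Lr/3}$ until they return or reach $B_\rho$, for decreasing dyadic $\rho$. Stop when at most four reach $B_\rho$. If fewer than four do, $K$ contributes nothing. If exactly four do, the unexplored component is a quad $Q$, and the contribution to the total variation is at most $2|K(Q)|$. Failure to stop at radius $2\rho$ requires six arms, and has probability at most $C(\rho/Lr)^{5/2}$. By (4.5) the total is at most
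$$C|K|\sum_\rho(\rho/Lr)^{5/2}(r/\rho)^{2.15}\le CL^{-2.15}|K|.\qquad∎$$

## V. Renormalisation

### Blocks and polymers

Fix a large $L$ not divisible by 3, and put $A=L^{10}$. In this section, constants written $C$ do not depend on $L$.

The blocks of level 0 are the sites. Blocks of level $j$ are centred on $r\Lambda$, where $r=L^j$. A block of level $j+1$ is the union of the blocks of level $j$ whose centres lie in its Voronoi hexagon, with three alternate sides included. The blocks are invariant under $120^\circ$ rotation, and lie within $0.6r$ of their centres.

Two blocks are adjacent if their centres are within $3r$. A *polymer* is a finite connected set of blocks. For a set $X$ of blocks, let $X^+$ be the union of the discs of radius $r$ about their centres, and let $\bar X$ be the set of their parents. Distinct components of $X$ give sets $X_i^+$ at distance more than $r$. Also $X^+$ is at distance at least $Lr/3$ from the complement of $\bar X^+$.

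An *activity* $K$ assigns to each polymer $X$ a measure $K(X)$ of mass zero on the routings of $X^+$. Its norm is
$$\|K\|=\sup_XA^{|X|}|K(X)|.$$
For a site weight $w$ of mass one and a reference density $q$, let $K_j(X)$ be the extension to $X^+$ of
$$\bigotimes_{b\in X}\big(w^{\otimes b}-\mu_q^{\otimes b}\big).$$
The product measure $w^{\otimes}$ on a finite union of blocks is the sum of these products over all subsets $X$, and each term factorises over the components of $X$. It follows that $K_{j+1}=\mathcal RK_j$, where
$$(\mathcal RK)(Y)=\sum_{X:\ \bar X=Y}\ \text{extension to $Y^+$ of }\bigotimes_iK(X_i). \tag{5.1}$$
Write $\mathcal R=\mathcal R_1+\mathcal R_2$, where $\mathcal R_1$ is the linear part, coming from connected $X$.

A polymer satisfies $|\bar X|\le C(1+|X|/L)$. There is therefore an absolute $m_0$ such that $|\bar X|\le|X|/2$ when $|X|>m_0$. Call $X$ *small* if $|X|\le m_0$. Then
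$$A^{-|X|}\le(2A)^{-|\bar X|}v(X), \tag{5.2}$$
where $v(X)=2^{m_0}$ for small $X$ and $v(X)=(2/A)^{|X|/2}$ otherwise. The sum of $v$ over the polymers containing a given block is at most $C$. Three kinds of terms in (5.1) can now be bounded.

1. Terms with $i$ components contribute at most $(2A)^{-|Y|}(CL^2|Y|\,\|K\|)^i/i!$. Thus $\mathcal R_2$ has Lipschitz constant at most $C_Lm$ on a small ball $\|K\|\le m$.
2. Linear terms with $|\bar X|<|X|$ have norm at most $CL^2A^{-1/2}\|K\|$.
3. For given $Y$ with $|Y|\ge2$, at most $CL$ polymers have $\bar X=Y$ and $|X|=|Y|$, since they are small and straddle a block boundary. Each gains a four-arm factor $CL^{-6/5}$. Together they have norm at most $CL^{-1/5}\|K\|$.

These bounds hold for all $q$. Only the $L^2$ single blocks inside a parent remain.

### The relevant direction

Put $s_j=s(L^j)$ and $\sigma_j=s_{j+1}/s_j\ge4$. Choose $j_0$ with $L^{j_0}\ge r_0$, and let
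$$I_j=\{q:\ |q-\tfrac12|s_{j+1}\le\eta\}.$$
Let $O_j$ be the derivative, at $q'=q$, of the activity of $w=\mu_{q'}$. It is supported on single blocks, and $\mathcal R_1O_j=O_{j+1}$.

Let $q\in I_j$, and let $b$ be the central block. For an activity $K$ covariant under translations and rotations, define
$$a=\frac{K(b)(Q_0)}{O_j(b)(Q_0)},\qquad U=As_ja,\qquad V=\|K-aO_j\|.$$
By Russo's formula, (F1) and (F2),
$$|O_j(b)|\le Cs_j,\qquad |O_j(b)(Q_0)|\ge cr^2\pi_4(Lr),\qquad |K(b)(Q_0)|\le C\pi_4(r,Lr)|K(b)|.$$
Quasi-multiplicativity then gives $\|K\|\asymp|U|+V$, with constants independent of $L$.

By Proposition 1, the single blocks of $K-aO_j$ contribute at most $CL^2L^{-2.15}V$ to (5.1). Combining this with the three bounds above, we obtain the following for large $L$. Let $j\ge j_0$ and $q\in I_{j+1}$. If two covariant activities have norms at most $m$, with $m$ small, the coordinates of their difference before and after one step satisfy
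$$V'+|U'-\sigma_jU|\le\tfrac18V+C_Lm(|U|+V). \tag{5.3}$$

**Proposition 2.** *For every $p$ there is $q=q(p)$ with $|q-p|\le C_L\varepsilon$, such that the activities of $w_p$ relative to $\mu_q$ satisfy*
$$\|K_j\|\le C_L\varepsilon\,2^{-j}\qquad(j\ge j_0). \tag{5.4}$$
*There is $p_c=\frac12+O_L(\varepsilon)$ for which one may take $q=\frac12$.*

*Proof:* Expanding the finite products gives
$$K_{j_0}=(p-q)O_{j_0}+O_L\big(\varepsilon+(p-q)^2\big). \tag{5.5}$$
Put $\delta_j=C_1\varepsilon2^{-j}$, with $C_1$ large depending on $L$. Suppose first that $p$ lies in the middle half of $I_{j_0}$. We construct nested compact intervals $\mathcal J_j\subset I_j$ of values of $q$, on which $|U_j|,V_j\le\delta_j$, and at whose ends $U_j$ takes the two values $\pm\delta_j$. The first interval exists by (5.5).

If $\mathcal J_j\subset I_{j+1}$, then (5.3) gives $V_{j+1}\le\delta_{j+1}$ on $\mathcal J_j$. It also shows that $U_{j+1}$ exceeds $\delta_{j+1}$ in modulus at the two ends, with opposite signs. Continuity provides $\mathcal J_{j+1}$. If this continues forever, take $q$ in the intersection.

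Otherwise choose $q\in\mathcal J_j\setminus I_{j+1}$. By (F2), $\ell(q)\le C_LL^j$. Each further step multiplies the norm by at most $C_L$. After a number of steps depending only on $L$, an interface crosses the annulus of radii $r,Lr/3$ with probability at most $L^{-3}$. From then on the single blocks contract as well, and every step at least halves the norm. This proves (5.4).

For the remaining $p$, take $q=p$ and apply the last paragraph from level $j_0$. To find $p_c$, fix $q=\frac12$ and construct nested intervals of values of $p$ instead. ∎

### Boundaries

In a sample, let $K_j^D$ be defined using only the random nodes in each block. A routing now also records the lead at which a boundary strand starts or ends, and the number of strands from the first lead to the second inside the set. Equation (5.1) is unchanged.

**Lemma 2.** *Use the same reference density for two site weights $w,w'$, and consider levels with $L^j\le c_DR$. Suppose that $|w-\mu_q|$, $|w'-\mu_q|$ and the norms of both bulk activities are at most a small $m$. Then the sample activities have norms at most $C_Lm$. If also $|w-w'|\le d$ and $\|K_j-K_j'\|\le d2^{-j}$, then $\|K^D_j-K_j'^D\|\le C_Ld2^{-j}$.*

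*Proof:* Say that $X$ has type 2 if $X^+$ contains a vertex of $RD$ or the end of a lead. Otherwise it has type 1 if $X^+$ meets the boundary, and type 0 if it does not. Type cannot decrease from $X$ to $\bar X$. Activities of type 0 are bulk activities or zero.

A small polymer beside a wall affects a distant routing only if four strands leave its neighbourhood. Beside a lead two strands are needed, since a single one must end in that lead. Along a straight side, either event requires three half-plane arms. So the at most $CL$ small polymers of type 1 in a parent of type 1 each gain a factor $CL^{-2}$.

At a corner, these events require an arm of each colour among the random sites. So the at most $C$ small polymers of type 2 each gain $CL^{-c}$, for every $q$.

Let $d_j^\tau$ be the norm of the difference on polymers of type $\tau$. Bounds 1 and 2 above now give
$$d^\tau_{j+1}\le\tfrac14d_j^\tau+C_L\max_{\tau'<\tau}d_j^{\tau'}\qquad(\tau=1,2),$$
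while the norms remain small. The same inequality holds for the norms themselves. Both claims follow by induction. ∎

From now on $L$ is fixed, and constants may depend on it.

## VI. Conductance and localisation length

### Proof of Theorem 1

Take $q=q(p)$ from Proposition 2. By Lemma 2, $\|K_j^D\|\le Cr^{-c_0}$, where $c_0=\log2/\log L$. At any level,
$$\sum_{X\ne\emptyset}\prod_i|K_j^D(X_i)|\le\exp\big(C_D(R/r)^2\|K_j^D\|\big)-1. \tag{6.1}$$
The term $X=\emptyset$ is percolation, and $\mathcal N_R$ depends on each $X_i^+$ only through its routing. Taking $r\asymp R$ in (6.1), and using Lemma 1, proves (2.3) for $Z_R$.

The variable $\mathcal N_R$ is bounded only by $C_DR$, so for the conductance we take $r\asymp R^{1-\kappa}$ with $\kappa>0$ small. Terms in which some $X_i^+$ has diameter at least half the distance between the leads contribute at most $R^Ce^{-c_DR/r}$. In every other term, each transmitted strand contains a piece of interface of diameter $r/2$ outside $X^+$. The number of disjoint such pieces has mean at most $C_D(R/r)^2$, by RSW and the BK inequality. By (6.1) the error is at most $C_D(R/r)^4r^{-c_0}$, a negative power of $R$. This proves (2.3).

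It remains to prove (2.2). We now use the reference density $\frac12$. Put $\Delta=p-p_c$, fix a small $\beta>0$, and let $J$ be the last level with $|\Delta|s_J\le\beta$. Suppose that $J\ge j_1$, where $j_1$ is large depending on $\beta$. We choose $\varepsilon_0$ after $\beta$ and $j_1$.

Consider the difference of the activities of $w_p$ and $w_{p_c}$. At level $j_0$ it is $\Delta\,(O_{j_0}+O(\varepsilon+|\Delta|))$. Put $y_j=V_j/|U_j|$ and $m_j=C(\varepsilon2^{-j}+|\Delta|s_j)$. Inductively, (5.3) gives
$$y_{j+1}\le\tfrac12y_j+Cm_j,\qquad U_{j+1}=\sigma_jU_j\big(1+O(y_j+m_j)\big).$$
Since $\sum_{j\le J}m_j\le C(\varepsilon+\beta)$, we get $U_J=A\Delta s_J(1+O(\varepsilon+\beta))$. The same calculation applies to the activity of $\mu_{1/2+\Delta'}$ when $|\Delta'|\le2|\Delta|$. The coordinate $U_J$ of $w_{p_c}$ is $O(\varepsilon)$, whereas $|\Delta|s_J\ge c\beta$. Hence there is $\Delta'$ between $\Delta/2$ and $2\Delta$ for which $w_p$ and $\mu_{1/2+\Delta'}$ have the same coordinate $U_J$.

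For the difference of these two activities, (5.3) shows that the inequality $|U_j|>V_j$ would persist up to level $J$. It therefore never holds. Then (5.3) gives $V_{j+1}\le V_j/2$, so the difference has norm at most $C2^{-j}$.

Take a rhombus of side $R=L^J$ as the sample. By Lemma 2 and the expansion used in (6.1), the weights of $\{\mathcal N_R=0\}$ under $w_p$ and $\mu_{1/2+\Delta'}$ differ by at most $CR^{-c}$. By (2.3), the crossing probabilities at densities $q(p)$ and $\frac12+\Delta'$ then differ by at most $CR^{-c}$. Monotonicity and (F2) give
$$|q(p)-\tfrac12-\Delta'|\le CR^{-c}/s_J\le|\Delta|/4.$$
This proves (2.2) in the case considered. For all other $p\neq p_c$, $|\Delta|$ is bounded below independently of $\varepsilon$, and (2.2) follows from $q(p)-\frac12=\Delta+O(\varepsilon)$. ∎

### Proof of Theorem 2

Write $\ell=\ell(q(p))$. For $R\asymp\ell$ large, (2.3) and RSW give $\mathbb E_pg_R\ge c$. Hence $\xi(p)\ge c\ell$.

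For the upper bound, fix a level $j\ge j_0$ at which $r$ is a large constant multiple of $\ell$. In the term indexed by $X$, classify the transmitted strands by the sets $X_i^+$ which they visit. The number in a class that misses some $X_i^+$ does not depend on the routing there. Since $K^D_j(X_i)$ has mass zero, that class contributes nothing. Thus only strands which visit every $X_i^+$ need be counted.

Complete the percolation outside $X^+$ by independent percolation inside. Call a block *bad* if there is a piece of interface of diameter $r/10$ within distance $10r$ of its centre. By (F2), this has probability at most a constant $\beta'$ that we may take as small as we wish. Distant blocks are independent.

The blocks met by a contributing strand, together with $X$, form a connected set $G$. Each block of $G$ is bad or is adjacent to $X$, or belongs to it. For a fixed $G$ with $m$ blocks,
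$$\sum_{X\subset G}A^{-|X|}\,\mathbf P(\text{all blocks of $G$ away from $X$ are bad})\le2^m\max(A^{-1},\beta')^{cm}. \tag{6.2}$$
At most $C^m$ such sets contain a given block, and here $c$ and $C$ are absolute. Since $m\ge cR/r$ and $\mathcal N_R\le CR$, we find $\mathbb E_pg_R\le CR\,e^{-cR/\ell}$ for $R\ge C\ell$. Therefore $\xi(p)\le C\ell\log(2\ell)$. The theorem follows from (2.2) and (F2). ∎

## VII. The density of states

Let $p=p_c$ and $q=\frac12$. Take $z<1$ and put $h=1-z^2$. For an edge $e$ at the origin,
$$(1-z\mathcal U)^{-1}(e,e)=(1-zu_ey)^{-1},$$
where the return amplitude $y$ is a real multiple of an SU(2) matrix, independent of $u_e$. The Haar average of the trace is $2-z^2\det y$.

Cut every edge other than $e$ independently with probability $h$. By Lemma 1, the smoothed density of states
$$\rho(h)=\int\frac{1-z^2}{|1-ze^{iE}|^2}\,d\varrho(E)$$
is, up to $O(h)$, the weight of the event that the strand from $e$ meets a cut before returning, averaged over $e$. We use $w_{p_c}$ in a very large central block and percolation outside it. The estimates below are uniform in this block, and the resolvent converges as the block grows because $z<1$.

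Put $\pi_j=\pi_2(L^j)$ and $H_j=hL^{2j}\pi_j$. Let $J$ be the first level with $H_J\ge H_*$, where $H_*$ is a large constant. We shall prove that
$$\rho(h)\asymp\pi_J=h^{1/7+o(1)}. \tag{7.1}$$

### Long interfaces are cut

Let $r=L^J$. We claim that, for large $H_*$, the disc $B_{10r}$ is unlikely to contain an uncut piece of interface of diameter $r/10$.

Define a scale $d$ by $hd^2\pi_2(d)\asymp1$. Such a piece crosses one of boundedly many lattice strips of width $r/100$. By (F1), the expected number of interfaces which start on one side of the strip and advance by $d$ is at most $Cr/d$. Explore one of them until it first reaches a given depth. In a fresh disc of radius $d/10$ ahead of the tip, count the edges whose two arms attach to the two sides of the explored curve within distance $d$. By RSW and quasi-multiplicativity, this count has mean of order $d^2\pi_2(d)$, and second moment of the order of the squared mean. The interface must traverse these edges before it advances by $d$. So each advance by $d$ meets a cut with conditional probability at least $c$. The probability in question is therefore at most $C(r/d)e^{-cr/d}$, which proves the claim.

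It follows that in pure percolation the strand from a principal edge is cut with probability at least $c\pi_J$. Indeed, it reaches distance $r$ with probability at least $c\pi_J$, and it does so uncut with probability at most a small multiple of $\pi_J$.

### Activities with cuts

Include the cuts in the reference measure, and let a routing record which boundary strands end at a cut. Denote the resulting map and activities by $\mathcal R^h$ and $K_j^h$.

In one term of (5.1), the cuts in the filling matter only if they fall on a strand which meets the boundary of $Y^+$ or of some $X_i^+$. Summing two-arm probabilities over the edges bounds the probability of this by $C|Y|H_j$. Hence $\|\mathcal R^hK-\mathcal RK\|\le CH_j\|K\|$ for small $K$.

A measure of mass zero, with or without cuts, has no effect on a distant routing unless some strand travels that far. With (5.2), this gives the following bound for $i$ linear steps from level $j$:
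$$\|\mathcal R_1^{\,i}\|\le CL^{2i}\pi_2(L^j,L^{j+i})\le CH_{j+i}/H_j .$$
The constant is independent of $i$, because we perform the $i$ steps at once. A polymer $X$ changes the two-arm factor by at most a power of $|X|$, which $v(X)$ absorbs.

Put $e_j=\|K_j^h-K_j\|/H_j$. Variation of constants gives, for $j\le J$,
$$e_j\le C\varepsilon+C\sum_{i<j}(\varepsilon2^{-i}+H_ie_i)(1+e_i).$$
Since $\sum_{i\le J}H_i\le C$, for small $\varepsilon$ we obtain
$$\|K_j^h-K_j\|\le C\varepsilon H_j\qquad(j\le J). \tag{7.2}$$

### Proof of Theorem 3

We leave the central block $b$ unexpanded, using $w^{\otimes b}$ in place of $w^{\otimes b}-\mu^{\otimes b}$. Routings of polymers containing $b$ also record the fate of the strand from $e$. We discard those in which it has already returned to $e$. Write the resulting family as $M_j^h+\tilde M_j^h$, where $M_j^h$ is its value for pure percolation.

As in (5.1), there are recursions
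$$M^h_{j+1}=\mathcal T^hM^h_j,\qquad \tilde M^h_{j+1}=\mathcal T^h\tilde M^h_j+\mathcal T_2^h(M_j^h+\tilde M_j^h,K^h_j).$$
Here $\mathcal T^h$ is linear, with norm at most an absolute constant $C_0$. The map $\mathcal T_2^h$ collects the terms with further components. It is linear in its first argument, Lipschitz in its second, and vanishes when the second does. Replacing $h$ by 0 in either map gives an error of relative size $CH_j$.

Without cuts, the strand from $e$ must escape, so $i$ steps of $\mathcal T^0$ have norm at most $C\pi_{j+i}/\pi_j$. Variation of constants and (5.4) give
$$\|M_j^0\|\le C\pi_j,\qquad\|\tilde M^0_j\|\le C\varepsilon\pi_j.$$
Put $d_j=\|M^h_j-M^0_j\|$ and $\tilde d_j=\|\tilde M^h_j-\tilde M^0_j\|$. Subtracting the recursions and using (7.2), we find
$$d_{j+1}\le C_0d_j+CH_j\pi_j,\qquad \tilde d_{j+1}\le(C_0+1)\tilde d_j+C\varepsilon(d_j+H_j\pi_j).$$
The sequence $H_j\pi_j$ grows by a factor of at least $L$ at each step, and $L>2(C_0+1)$. Hence $d_j\le CH_j\pi_j$ and $\tilde d_j\le C\varepsilon H_j\pi_j$. At level $J$ we therefore have
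$$\|M_J^h\|\le C\pi_J,\qquad\|\tilde M_J^h\|\le C\varepsilon\pi_J,\qquad\|K_J^h\|\le C\varepsilon.$$

Expand the weight of the cutting event at this level. As in the proof of Theorem 2, components not visited by the strand cancel. Redefine bad blocks using uncut pieces of interface. They are rare by the choice of $H_*$, so (6.2) makes the expansion summable. The term consisting of $M_J^h$ alone is the percolation probability. After averaging over $e$, it lies between $c\pi_J$ and $C\pi_J$. Every other term contains $\tilde M_J^h$ or a factor $K_J^h$, and together these terms are $O(\varepsilon\pi_J)$. This proves (7.1).

Finally, $\varrho$ is a positive measure, and the Poisson kernel is comparable to $h/(h^2+E^2)$. Thus $\varrho([-E,E])\le CE\rho(E)\le E^{8/7+o(1)}$. Using this bound on dyadic intervals outside $[-E,E]$ gives
$$\rho(h)\le Ch^{-1}\varrho([-E,E])+hE^{-6/7+o(1)}.$$
For $h=E^{1+\kappa}$, with any fixed $\kappa>0$, the last term is negligible compared with (7.1). So $\varrho([-E,E])\ge E^{(1+\kappa)8/7+o(1)}$. Letting $\kappa\downarrow0$ completes the proof. ∎

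## Appendix: Percolation in an annulus

Consider a flat cylinder of circumference $2\pi$ and height $\tau$, whose boundary colour changes at $m$ marked points $\theta$. Let $\mathcal P(\tau,\theta)$ be the limiting law of their pairing by interfaces.

**Lemma 3.** *(a) In the limit of (F3), let $\Omega_i$ be uniformly bounded, doubly connected lattice domains with $m$ marked points. Suppose that their uniformising maps from cylinders converge locally uniformly to a univalent map, that the heights converge to $\tau\in(0,\infty)$, and that the marked points converge to distinct points $\theta$. Then the law of the pairing converges to $\mathcal P(\tau,\theta)$.*

*(b) Let $\tau$ lie in a compact subset of $(0,\infty)$, and let the marked points be at mutual distance at least $\gamma$, with $\gamma\le1$. Changing $\tau$ and $\theta$ by at most $\delta$ changes $\mathcal P$ by at most $Cm(\delta/\gamma)^{0.9}$ in total variation.*

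*Proof:* (a) Measure distances in the cylinder. An *excursion* is an interface running from boundary to boundary. Call it *deep* if it reaches distance $u$ from the boundary. For small $u$, by (F2), all other excursions have diameter much less than the gaps between marked points, with high probability. Removing them, innermost first, does not change the pairing. The pairing is therefore determined by the deep excursions and the order of their ends among the marked points.

For $s\ll u$, let $\Omega^s$ be the smooth domain obtained from the limit domain by removing collars of width $s$, with the marked points projected onto its boundary. By (F3) and (F1), the ends of its deep excursions are, with probability tending to one as $s\to0$, more than $3\sqrt s$ from each other and from the marked points.

We claim that each deep excursion of $\Omega^s$, when continued, ends on $\partial\Omega_i$ within $\sqrt s$ of the projection of its own end. Cover the boundary by overlapping rectangles of size of order $u$. From a given edge on the inner sides of one rectangle, explore the interface inside it. Stop when it first comes within $s$ of the boundary, in the middle part of the rectangle. The expected number of edges for which this happens is bounded independently of $s$.

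Resample the explored sites independently. With probability tending to one, the half-annulus of radii $2s$ and $\sqrt s$ about the foot of the tip then contains both a black and a white path from boundary to boundary. Follow each from the side facing its own colour, until it meets the explored curve. These two pieces use no resampled sites, and they force the continuation to end between their feet. Summing over the starting edges proves the claim.

The deep excursions of $\Omega_i$ and $\Omega^s$ thus correspond one to one, in the same order. The two pairings agree with high probability. Now apply (F3), and let $s\to0$ and $u\to0$, using (b).

(b) We may assume $\delta\ll\gamma$. Work on a lattice cylinder. The change of parameters can be made by freezing or recolouring boundary boxes of size $\delta$, one at a time. Consider a box at distance $d$ from the nearest marked point, with $C\delta\le d\le c\gamma$.

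If this box changes the pairing, the interfaces from four marked points must reach it. This requires three half-plane arms from radius $C\delta$ to $d/2$ about the box. It also requires two half-plane arms from radius $3d$ to $c'\gamma$ about the marked point. These arms lie between interfaces, so they use no frozen sites. By (F1) the probability is at most $C(\delta/d)^2(d/\gamma)$.

Closer boxes cost $C\delta/\gamma$ each, by the second condition. More distant boxes cost $C(\delta/d)^2$ each, by the first. The sum over all boxes is at most $Cm(\delta/\gamma)\log(\gamma/\delta)$. ∎
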